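\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}

\title{No exceptional bigeodesics in dynamical\\ Brownian last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brownian last passage percolation is the variational form of a system of Brownian motions with one-sided reflection. Let its noise evolve in time, by resampling on unit intervals or by the Ornstein--Uhlenbeck flow. One may then ask whether there are exceptional times at which a non-trivial bi-infinite geodesic exists. The problem is critical, and the best result so far, due to Bhatia, is that such times form a set of Hausdorff dimension zero. We prove that the set is almost surely empty. The question is reduced to a small ball estimate at a single time (Section~\ref{secModel}), after geodesics have been shown to be directed at all times (Section~\ref{secDir}). The estimate follows by comparison with stationary systems whose slope changes from scale to scale (Section~\ref{secAsy}). Its precision comes from a negative dependence property of these systems, which we derive from Burke's theorem (Section~\ref{secStat}).
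\end{abstract}

\section{Introduction}

In his Saint-Flour lectures of 1984, Kesten recorded a question of Furstenberg~\cite{Kes86}: can a random metric on the plane have a \emph{bigeodesic}, that is, a doubly infinite path all of whose finite pieces are optimal? The expected answer was negative, but proofs came much later. For last passage percolation with exponential weights they are due to Basu, Hoffman and Sly~\cite{BHS22} and to Bal\'azs, Busani and Sepp\"al\"ainen~\cite{BBS20}. A recent preprint~\cite{OAI26} treats planar first passage percolation.

An event of probability zero can still occur at exceptional times once the environment is set in motion. Critical planar percolation is the standard example: when the sites of the triangular lattice are resampled, infinite clusters do appear~\cite{SchS10}. Bhatia~\cite{Bha25a} raised the corresponding question for bigeodesics. The KPZ exponents do not decide it. A geodesic of length $n$ with a given direction visits a given unit cell with probability of order $n^{-2/3}$. There are $n^{1/3}$ distinguishable directions, and the geodesic renews itself about $n^{1/3}$ times per unit of time~\cite{GH24}. The product of these three numbers is of order one. An estimate which loses a factor $n^{o(1)}$ can therefore show that exceptional times are rare, but not that they are absent.

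We prove that they are absent in Brownian last passage percolation. Our starting point is the treatment of one-sided reflected Brownian motions by Weiss, Ferrari and Spohn~\cite{WFS17}. There the Skorokhod construction turns particle positions into last passage times, Burke's theorem provides stationary systems, and two systems with slightly different densities are compared through the exit point of the maximizing path. We use such a comparison on all scales at once.

In outline, we introduce a Lipschitz function $d$ of the noise which measures how far the configuration is from having a bigeodesic, and we prove
\begin{equation}\label{eqIntro}
 \Pb(d\le\e)\le C\e^2\log(1/\e).
\end{equation}
Up to the logarithm, this is how the distance to a point behaves in the plane. Planar Brownian motion does not hit points, and the logarithm is just small enough for the usual capacity argument to survive.

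The difficulty lies in \eqref{eqIntro}. In the static problem, one tilted stationary system on each side of the origin reduces the question to a random walk staying negative. This idea is from~\cite{BBS20}. For an approximate bigeodesic the tilt has to decrease with the distance from the origin. The increments of the resulting walk are dependent, and a constant factor lost at each change of tilt would be too much. We show that the dependence has a favourable sign, so that optional stopping holds as an inequality and only one constant is lost in total.

The paper is arranged as follows. Section~\ref{secModel} contains the model, the theorem, and its deduction from three propositions. The first two are proved in Section~\ref{secDir}. Section~\ref{secStat} deals with jointly stationary systems, and Section~\ref{secAsy} proves the third proposition, which is the precise form of \eqref{eqIntro}. Constants $C$ may change from line to line.

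\section{Reflected Brownian motions with evolving noise}\label{secModel}

We first describe the static model and then let its noise evolve.

\subsection{Last passage percolation}

Let $\omega=(B_k)_{k\in\Z}$ be independent two-sided standard Brownian motions. A \emph{staircase} is an up-right path made of horizontal segments on the levels $\R\times\{k\}$ and of vertical unit steps. Its weight is the sum of the increments of the $B_k$ along its horizontal segments. We write $s_k$ for the position of its step from level $k$ to level $k+1$. For $x\le y$ and $m\le n$, the maximal weight from $(x,m)$ to $(y,n)$ is
\begin{equation}
 L(x,m;y,n)=\max_{x=s_{m-1}\le s_m\le\dots\le s_n=y}\ \sum_{k=m}^n\big(B_k(s_k)-B_k(s_{k-1})\big).
\end{equation}
Thus $y\mapsto L(0,1;y,n)$ is the $n$-th of a system of Brownian motions started at zero, each reflected off the previous one~\cite{WFS17}.

A maximizing staircase is a \emph{geodesic}. An infinite staircase is a geodesic if all its finite pieces are, and a doubly infinite geodesic is a \emph{bigeodesic}. Horizontal and vertical lines are bigeodesics, and we call them \emph{trivial}.

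Three standard facts will be used. First, by exchanging two paths at a point where they meet,
\begin{equation}\label{eqCross}
 L(x,m;y',n')+L(x',m;y,n)\le L(x,m;y,n)+L(x',m;y',n')
\end{equation}
whenever $x\le x'\le y\le y'$ and $m\le n'\le n$. Second, the model is invariant under vertical shifts and under the \emph{rotation} $(x,k)\mapsto(-x,1-k)$. Third, $(L(0,1;y,n))_{n\ge1}$ has the law of $(\sqrt y\,\lambda_n)_{n\ge1}$, where $\lambda_n$ is the largest eigenvalue of the $n\times n$ corner of an infinite GUE matrix with entries of variance one~\cite{Bar01}. By~\cite{LR10},
\begin{equation}\label{eqTail}
 \Pb\big(|\lambda_n-2\sqrt n|\ge sn^{-1/6}\big)\le Ce^{-s^{3/2}/C},\qquad 1\le s\le n^{2/3}.
\end{equation}

\subsection{Dynamics and main result}

Let $(\omega_t)_{t\in\R}$ be one of the following two stationary reversible Markov processes, with right-continuous paths.
\begin{itemize}
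\item[(i)] \emph{Resampling}~\cite{Bha25b}. For each $j,k\in\Z$, the increments of $B_k$ on $[j,j+1]$ are replaced by an independent copy at rate one.
\item[(ii)] \emph{Ornstein--Uhlenbeck flow}~\cite{GH24}. The process is Gaussian, and the noises at times $t$ and $t'$ have correlation $e^{-|t-t'|}$.
\end{itemize}

\begin{thm}\label{thmMain}
For either dynamics, almost surely there is no $t\in\R$ for which $\omega_t$ has a non-trivial bigeodesic.
\end{thm}

\subsection{Previous results}

For exponential weights under resampling, Bhatia~\cite{Bha25a} showed that with probability at least $c/\log n$ there is a time in $[0,1]$ at which a non-trivial geodesic of length $n$ has its midpoint at the origin. He conjectured that the exceptional times, if there are any, have Hausdorff dimension zero.

For the Brownian model with dynamics (i), he bounded the dimension by $1/2$ in~\cite{Bha25b}. In~\cite{Bha26} he proved that it is zero, that the Hausdorff measure vanishes for a subpolynomially decaying gauge, and that exceptional bigeodesics with a fixed deterministic non-axial direction do not occur. This is the work closest to ours. It leaves open whether exceptional times exist when the direction is free. Theorem~\ref{thmMain} answers this question, and its proof does not use these papers. We do not treat the exponential model.

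\subsection{Reduction to a fixed time}

Call $F$ a \emph{$c$-Lipschitz observable} if it is a continuous function of the increments of finitely many $B_k$ on a bounded interval, and
\[
 |F(\omega+h)-F(\omega)|\le c\Big(\sum_k\int h_k'(x)^2\,dx\Big)^{1/2}
\]
for all Cameron--Martin shifts $h$. By the Cauchy--Schwarz inequality, $L(x,m;y,n)$ is $\sqrt{y-x}$-Lipschitz. Taking maxima and minima preserves the constant.

\begin{prop}\label{propHit}
Let $F$ be a $c$-Lipschitz observable and let $\varphi\colon\R\to[0,1]$ be Lipschitz and piecewise $C^1$. Then
\[
 \Pb\big(\varphi(F(\omega_t))=1\text{ for some }t\in[0,1]\big)\le e\big(\E\,\varphi(F)^2+c^2\,\E\,\varphi'(F)^2\big)^{1/2}.
\]
In particular, for $a\in\R$ and $\eta>0$,
\begin{equation}\label{eqHit}
 \Pb\big(F(\omega_t)\le a\text{ for some }t\in[0,1]\big)\le e\big((1+c^2\eta^{-2})\,\Pb(F\le a+\eta)\big)^{1/2}.
\end{equation}
\end{prop}

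From now on $r$ and $R$ denote powers of two, and $\rho_r=(r^{-1}\log r)^{1/3}$. We cut the plane between the levels $0$ and $1$ and set
\begin{equation}
\begin{gathered}
 U_r(u,x)=L(u,1-r;x,0),\qquad V_r(x,v)=L(x,1;v,r),\\
 Z_r(x;u,v)=U_r(u,x)-U_r(u,0)+V_r(x,v)-V_r(0,v).
\end{gathered}
\end{equation}
By \eqref{eqCross}, the differences $U_r(u,x)-U_r(u,0)$ and $V_r(x,v)-V_r(0,v)$ are non-decreasing in $u$ and $v$ if $x\ge0$, and non-increasing if $x\le0$.

For an integer $K\ge1$ let $w_r=Kr\rho_r$. A pair $(K,r_0)$ is \emph{admissible} if $r/K-w_r\ge r^{2/3}$ for all $r\ge r_0$. For $\theta\in[1/K,K]$, $r\ge r_0$ and $0\le x\le r^{2/3}$, put
\begin{equation}
 Z_r^\pm(x;\theta)=Z_r(\pm x;\,-\theta r\mp w_r,\ \theta r\mp w_r),
\end{equation}
and define
\begin{equation}
 d_R=\min_{\theta\in[1/K,K]}\ \max_{r_0\le r\le R}\ \max_{\pm}\ \max_{0\le x\le r^{2/3}}\frac{Z_r^\pm(x;\theta)-K}{\sqrt r}.
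\end{equation}
Each of the four passage times in $Z_r^\pm$ has horizontal length at most $2Kr$. Hence $d_R$ is a $4\sqrt{2K}$-Lipschitz observable, for every $R$.

\begin{prop}\label{propNec}
Almost surely, for every $t\in[0,1]$ such that $\omega_t$ has a non-trivial bigeodesic, there is an admissible pair $(K,r_0)$ with $d_R(\omega_t)\le0$ for all $R\ge r_0$.
\end{prop}

\begin{prop}\label{propSmall}
For every admissible pair there are $C,\e_0>0$ such that
\[
 \Pb(d_R\le\e)\le C\e^2\log(1/\e)\qquad\text{for }0<\e\le\e_0\text{ and }R\ge\e^{-7}.
\]
\end{prop}

Together these statements give the theorem.

\begin{proof}[Proof of Theorem~\ref{thmMain}]
By stationarity it suffices to consider $t\in[0,1]$. There are countably many admissible pairs. By Proposition~\ref{propNec} it is therefore enough to show, for a fixed pair, that
\begin{equation}\label{eqGoal}
 \lim_{R\to\infty}\Pb\big(d_R(\omega_t)\le0\text{ for some }t\in[0,1]\big)=0.
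\end{equation}
Fix an integer $k_0\ge1$ with $e^{-k_0}\le\e_0$. Let $k_1=\lfloor\frac17\log R\rfloor$ and $\Lambda=\log(k_1/k_0)$, so that $\Lambda\to\infty$. Take $\varphi(s)=1$ for $s\le e^{-k_1}$, $\varphi(s)=0$ for $s\ge e^{-k_0}$, and
\[
 \varphi(s)=\Lambda^{-1}\log\big(k_0^{-1}\log(1/s)\big)
\]
in between. Proposition~\ref{propSmall} gives
\[
 \E\,\varphi'(d_R)^2\le\frac1{\Lambda^2}\sum_{k=k_0}^{k_1-1}\frac{e^{2k+2}}{k^2}\,\Pb(d_R\le e^{-k})\le\frac{C}{\Lambda^2}\sum_{k=k_0}^{k_1-1}\frac1k\longrightarrow0.
\]
For fixed $s\in(0,\e_0)$ we have $\E\,\varphi(d_R)^2\le\Pb(d_R\le s)+\varphi(s)^2$, and $\varphi(s)\to0$ as $R\to\infty$. Letting $s\to0$ afterwards shows that $\E\,\varphi(d_R)^2\to0$. Now \eqref{eqGoal} follows from Proposition~\ref{propHit}.
\end{proof}

\section{Directions of geodesics}\label{secDir}

In this section we show that at all times a non-trivial bigeodesic follows a line of finite positive slope. The argument from curvature is classical, see Newman~\cite{New95}. The use of capacities on Wiener space to obtain statements for all times goes back to Fukushima~\cite{Fuk84}.

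\subsection{Estimates valid at all times}

\begin{proof}[Proof of Proposition~\ref{propHit}]
For a stationary reversible Markov process with Dirichlet form $\mathcal D$, and a continuous function $f$ in its domain, the maximal inequality of Kipnis and Varadhan~\cite{KV86} states that
\[
 \Pb\Big(\sup_{0\le t\le1}|f(\omega_t)|\ge1\Big)\le e\big(\E f^2+\mathcal D(f)\big)^{1/2}.
\]
For (ii), $\mathcal D(f)=\E\|\nabla f\|^2$, where $\nabla$ is the Malliavin gradient. For (i), $\mathcal D(f)$ is the sum over all unit intervals of the expected variance of $f$ with respect to the noise on that interval. By the Gaussian Poincar\'e inequality this is at most $\E\|\nabla f\|^2$.

It remains to take $f=\varphi(F)$, for which $\|\nabla f\|\le c|\varphi'(F)|$ almost surely. A piecewise linear $\varphi$ gives \eqref{eqHit}.
\end{proof}

Write $L_r^k(x,y)=L(x,kr+1;y,(k+1)r)$, so that $U_r=L_r^{-1}$ and $V_r=L_r^0$. Let $\G_r$ be the event that, for all $-r^{70}\le x\le y\le r^{70}$, $k\in\{-2,-1,0,1\}$ and $i\in\{0,1\}$,
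\begin{equation}\label{eqG}
\begin{aligned}
 \big|L_r^k(x,y)-2\sqrt{r(y-x)}\big|&\le C_0\rho_r^2\sqrt{r(y-x)}+r^{-2},\\
 |B_i(y)-B_i(x)|&\le r\sqrt{y-x}+r^{-2}.
\end{aligned}
\end{equation}
This event is invariant under the rotation.

A second event will exclude horizontal directions. With $y_i=r^{1+20i}$, let
\[
 \Delta_i=L(y_{i-1},0;y_i,r)-L(y_{i-1},1;y_i,r),\qquad i=1,2,3,
\]
and let $\Hc_r$ be the event that $\max_i\Delta_i/\sqrt{y_i}>r^{-8}$.

\begin{lem}\label{lemGood}
The constant $C_0$ can be chosen such that
\[
 \Pb\big(\omega_t\notin\G_r\cap\Hc_r\text{ for some }t\in[0,1]\big)\le Cr^{-2}.
\]
\end{lem}

\begin{proof}
Let $F$ be the maximum, over all the inequalities \eqref{eqG}, of the left side minus the first term on the right. It is $2r^{35}$-Lipschitz.

The grid $r^{-20}\Z$ contributes $O(r^{180})$ pairs $x\le y$. By \eqref{eqTail} with $s=C_0(\log r)^{2/3}$ and $C_0$ large, all the corresponding terms are non-positive with probability $1-O(r^{-100})$. With probability $1-O(r^{-100})$ again, each of the $4r$ Brownian motions involved oscillates by at most $r^{-9}$ on every grid cell. Moving an endpoint within a cell then changes each term by $O(r^{-8})$. Hence $\Pb(F\ge r^{-2}/2)\le Cr^{-100}$, and \eqref{eqHit} applied to $-F$ gives the bound for $\G_r$.

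The $\Delta_i$ depend on disjoint strips and are independent. By the rotation, $\Delta_i$ has the law of $\sqrt{y_i-y_{i-1}}\,(\lambda_{r+1}-\lambda_r)$. Let $M$ be the $(r+1)\times(r+1)$ corner of the GUE matrix. Let $\xi$ be the component of its last column along the top eigenvector of the $r\times r$ corner. Then $|\xi|^2$ is exponential with mean one, and the Schur complement formula gives
\[
 \frac{|\xi|^2}{\lambda_{r+1}-\lambda_r}\le\lambda_{r+1}-M_{r+1,r+1}\le2\|M\|.
\]
Thus $\Pb(\lambda_{r+1}-\lambda_r\le4r^{-8})\le8r^{-7}+\Pb(\|M\|>r)\le Cr^{-7}$. The $2$-Lipschitz observable $\max_i\Delta_i/\sqrt{y_i}$ is therefore at most $2r^{-8}$ with probability $O(r^{-21})$. Now \eqref{eqHit} with $a=\eta=r^{-8}$ gives the bound $Cr^{-5/2}$ for $\Hc_r$.
\end{proof}

\subsection{Straightness}

\begin{lem}\label{lemMid}
Assume $\G_r$. Let $k\in\{-2,-1,0\}$, and let $x,z\in[-r^{70},r^{70}]$ with $z-x\ge1/r$. If $y$ maximizes $L_r^k(x,y)+L_r^{k+1}(y,z)$ over $[x,z]$, then
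\[
 y-x=\tfrac12(z-x)(1+\eta)\qquad\text{with }|\eta|\le C\rho_r.
\]
\end{lem}

\begin{proof}
Compare $y$ with the midpoint of $[x,z]$. Since $\sqrt{1+\eta}+\sqrt{1-\eta}\le2-\eta^2/4$, the bound \eqref{eqG} gives
\[
 \frac{\eta^2}{2\sqrt2}\sqrt{r(z-x)}\le4C_0\rho_r^2\sqrt{r(z-x)}+4r^{-2}.
\]
As $r(z-x)\ge1$ and $r^{-2}\le\rho_r^2$, the claim follows.
\end{proof}

\begin{lem}\label{lemRay}
Assume that $\G_r\cap\Hc_r$ holds for all large $r$. Let $\gamma$ be a semi-infinite geodesic that begins with the step from $(s_0,0)$ to $(s_0,1)$. Then $\gamma$ visits all levels $k\ge0$. Unless it is a vertical ray, there is $\theta\in(0,\infty)$ such that $s_r=\theta r+O(r\rho_r)$.
\end{lem}

\begin{proof}
We first show that $s_r\le y_3=r^{61}$ for all large $r$, where $s_r=\infty$ if $\gamma$ never leaves the levels up to $r$. Suppose not, and take $r\ge|s_0|$. Then $\gamma$ contains a point $(y_3,n')$ with $1\le n'\le r$. As $\gamma$ is a geodesic, for $x\in[y_{i-1},y_i]$,
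\[
 B_0(x)-B_0(s_0)+L(x,1;y_3,n')\le L(s_0,1;y_3,n').
\]
By \eqref{eqCross} the endpoint $(y_3,n')$ can be replaced by $(y_i,r)$ on both sides. Splitting a path at the position $y_{i-1}$, we obtain
\[
 B_0(x)-B_0(s_0)+V_r(x,y_i)\le V_r(s_0,y_i)\le V_r(s_0,y_{i-1})+V_r(y_{i-1},y_i).
\]
Maximizing over $x$ and using \eqref{eqG} gives, for large $r$ and $i=1,2,3$,
\[
 \Delta_i\le B_0(s_0)-B_0(y_{i-1})+V_r(s_0,y_{i-1})\le r^2\sqrt{y_{i-1}}=r^{-8}\sqrt{y_i}.
\]
This contradicts $\Hc_r$.

Now put $X_r=s_r-s_0$. If $\gamma$ is not vertical, then $X_r\ge1/r$ for large $r$, and Lemma~\ref{lemMid} applies with $(x,y,z)=(s_0,s_r,s_{2r})$. It gives
\begin{equation}\label{eqChain}
 \frac{X_r}{r}=\frac{X_{2r}}{2r}\big(1+O(\rho_r)\big).
\end{equation}
Since $\sum_{i\ge0}\rho_{2^ir}\le C\rho_r$, the ratio $X_r/r$ converges to some $\theta\in(0,\infty)$ with an error $O(\rho_r)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propNec}]
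By Lemma~\ref{lemGood} and the Borel--Cantelli lemma, almost surely the hypothesis of Lemma~\ref{lemRay} holds for every $\omega_t$ with $t\in[0,1]$, for all its vertical shifts, and for their rotations.

Let $\gamma$ be a non-trivial bigeodesic of such an $\omega_t$. It has a vertical step. Lemma~\ref{lemRay}, applied in both directions from this step, shows that it visits all levels. The sequence $(s_k)_{k\in\Z}$ is not constant. Applying the lemma from a sufficiently low level and, after rotation, from a sufficiently high one, we find $s_k\to\pm\infty$ as $k\to\pm\infty$. Applying it at the step $s_0$ then gives
\[
 s_r=\theta r+O(r\rho_r),\qquad s_{-r}=-\theta'r+O(r\rho_r),\qquad\theta,\theta'\in(0,\infty).
\]
The point $s_0$ maximizes $x\mapsto U_r(s_{-r},x)+V_r(x,s_r)$, so Lemma~\ref{lemMid} forces $\theta=\theta'$.

Modify $\gamma$ on a bounded piece so that it steps from level $0$ to level $1$ at position $0$. This changes its weight by a finite amount which does not depend on $r$. Hence, for some finite $K$ and all large $r$,
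\[
 Z_r(x;s_{-r},s_r)\le Z_r(s_0;s_{-r},s_r)\le K,\qquad x\in[s_{-r},s_r].
\]
Enlarge $K$ so that $\theta\in[1/K,K]$ and $|s_{\pm r}\mp\theta r|\le w_r$ for large $r$. The monotonicity of $Z_r$ in $u$ and $v$ then gives $Z_r^\pm(x;\theta)\le K$ for all large $r$. It remains to choose $r_0$ large enough.
\end{proof}

\section{Stationary systems with several slopes}\label{secStat}

The rest of the paper concerns a single time. Seen from a distant source, the profile of passage times is a Brownian motion with drift. We need the joint behaviour of these profiles for different drifts.

\subsection{Busemann functions and a persistence estimate}

For $\mu>0$ define, as $R\to\infty$,
\begin{equation}
\begin{aligned}
 a_\mu(x)&=\lim\big(U_R(-R/\mu^2,x)-U_R(-R/\mu^2,0)\big),\\
 b_\mu(x)&=\lim\big(V_R(x,R/\mu^2)-V_R(0,R/\mu^2)\big).
\end{aligned}
\end{equation}
For each $\mu$ these limits exist almost surely, and they are standard Brownian motions with drifts $\mu$ and $-\mu$~\cite{ARS20,SS23}. The two families are independent, and $(b_\mu(x))_{\mu,x}$ has the law of $(a_\mu(-x))_{\mu,x}$. For fixed $\mu$ and $|\delta|<\mu$ put
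\begin{equation}
 S_\delta=a_{\mu+\delta}+b_{\mu-\delta}.
\end{equation}
This is a Brownian motion with variance $2$ and drift $2\delta$. By \eqref{eqCross} its increments are non-decreasing in $\delta$. The family $(S_{-\delta}(-x))_{\delta,x}$ has the law of $(S_\delta(x))_{\delta,x}$.

For $m=2^J$ and $0\le j\le J$ let
\begin{equation}\label{eqScales}
 \kappa_j=2^{(j-J)/10},\qquad\delta_j=\kappa_j2^{-j/2}.
\end{equation}
The $\delta_j$ decrease from $m^{-1/10}$ to $m^{-1/2}$, and $\sum_j\kappa_j$ is bounded uniformly in $J$.

\begin{prop}\label{propPers}
Let $K,A\ge1$ and $\mu>A\delta_0$. Let $\mathcal E^\pm$ be the event that
\[
 S_{\mp A\delta_j}(\pm x)\le K+2\kappa_j2^{j/2}\qquad\text{for all }0\le j\le J\text{ and }0\le x\le2^j.
\]
Then $\Pb(\mathcal E^+\cap\mathcal E^-)\le C/m$, where $C$ depends only on $K$ and $A$.
\end{prop}

This is the order of magnitude for a single two-sided Brownian motion. The reason is the next lemma. A functional is called \emph{increasing} in the increments of a process if it does not decrease when a non-decreasing function is added to the process. Decreasing functionals are defined in the same way.

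\begin{lem}[Negative dependence]\label{lemND}
Fix $\delta$ and $y\in\R$. Let $F$ be a bounded functional of the increments on $(-\infty,y]$ of finitely many $S_{\delta'}$, decreasing in those with $\delta'<\delta$. Let $G$ be a square integrable increasing functional of the increments of $S_\delta$ on a bounded interval $[y,y']$. Then $\E(FG)\ge\E F\,\E G$.
\end{lem}

Nothing is assumed about how $F$ depends on the slopes $\delta'\ge\delta$. For these slopes the lemma is an independence property of the kind used in~\cite{BBS20} and studied by Shen~\cite{She}. What we add is the inequality for the smaller slopes. It is used below in the manner of the demimartingale inequalities of Newman and Wright~\cite{NW82}.

\begin{proof}[Proof of Proposition~\ref{propPers}]
Let $I_0=[0,1]$ and $I_j=[2^{j-1},2^j]$ for $j\ge1$, and set $\delta(x)=\delta_j$ on $I_j$. Let $W$ be the continuous process with $W(0)=0$ whose increments on $I_j$ are those of $S_{-A\delta_j}$. Since the $\delta_j$ decrease, $W\le S_{-A\delta_j}$ on $I_j$. Put
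\[
 Y(x)=K+3+4\int_0^x\delta(y)\,dy-W(x),\qquad\tau=\inf\{x\ge0:Y(x)\le0\}.
\]
For $x\in I_j$ with $j\ge1$, the integral is at least $\delta_{j-1}2^{j-1}\ge\frac12\kappa_j2^{j/2}$. Hence $\mathcal E^+\subset\{\tau>m\}$. On $I_j$, the increments of $Y$ are those of a Brownian motion with variance $2$ and drift $A'\delta_j$, where $A'=2A+4$.

Let $\mathcal E$ be either $\mathcal E^-$ or the sure event. We may assume $\Pb(\mathcal E)>0$, and we write $\Pb'$ and $\E'$ for conditioning on $\mathcal E$. The event $\mathcal E$ involves only positive slopes and the negative half-line. So if $[y,y']\subset I_j$, Lemma~\ref{lemND} applies with $\delta=-A\delta_j$ and $F=\Id_{\mathcal E}\Id_{\tau>y}$. We use it twice.

\emph{Step 1.} Taking $G=W(y')-W(y)$ gives
\[
 \E'\big((Y(y')-Y(y))\Id_{\tau>y}\big)\le A'\delta_j(y'-y)\,\Pb'(\tau>y).
\]
Sum this over the cells of a dyadic partition of $[0,2^j]$. The left sides add up to $\E'Y(\tilde\tau\wedge2^j)-Y(0)$, where $\tilde\tau$ is $\tau$ rounded up to the grid. Let the mesh tend to zero. By continuity and dominated convergence,
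\begin{equation}\label{eqStop}
 \E'\big(Y(2^j)\Id_{\tau>2^j}\big)\le K+3+A'\int_0^{2^j}\delta(y)\,\Pb'(\tau>y)\,dy\le CT_j.
\end{equation}
Here
\[
 q_j=2^{j/2}\,\Pb'(\tau>2^j),\qquad T_j=1+\sum_{i=1}^j\kappa_iq_{i-1}.
\]

\emph{Step 2.} For $j<J$, let $N_j$ be the event that $Y(x)-Y(2^j)>-\alpha2^{j/2}$ for all $x\in I_{j+1}$. Since $\delta_{j+1}2^{j/2}\le1$, Brownian scaling provides $\alpha=\alpha(A)>0$ with $\Pb(N_j)\le1/2$ for all $j$. Lemma~\ref{lemND} with $G=-\Id_{N_j}$ gives
\[
 \Pb'\big(\{\tau>2^j\}\cap N_j\big)\le\tfrac12\,\Pb'(\tau>2^j).
\]
If $\tau>2^{j+1}$, then $N_j$ occurs or $Y(2^j)\ge\alpha2^{j/2}$. By Markov's inequality and \eqref{eqStop},
\[
 q_{j+1}\le2^{-1/2}q_j+CT_j.
\]
As $T_j$ is non-decreasing and $q_0\le1\le T_0$, this implies $q_j\le CT_j$. Then $T_{j+1}\le(1+C\kappa_{j+1})T_j$. Since $\sum_j\kappa_j$ is bounded, so are $T_J$ and $q_J$.

We have shown that both $\Pb(\mathcal E^+\mid\mathcal E^-)$ and $\Pb(\mathcal E^+)$ are at most $Cm^{-1/2}$. Finally, $\Pb(\mathcal E^-)=\Pb(\mathcal E^+)$ by symmetry.
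\end{proof}

\subsection{Burke's theorem and the joint law}

Let $f$ and $g$ be continuous functions on $\R$, each with the same asymptotic slope at $+\infty$ and $-\infty$, and let the slope of $g$ be the larger one. Set
\begin{equation}
 \mathcal T(f,g)=(\tilde f,\tilde g)=(f+M,\,g-M),\qquad M(x)=\sup_{y\le x}\big(g(y)-f(y)\big).
\end{equation}
Thus $\tilde f$ is the Skorokhod reflection of $f$ off $g$. The map exchanges the two slopes and preserves $f+g$. We use two known results, in which processes are considered up to additive constants.

\begin{itemize}
\item \emph{Burke's theorem}~\cite{HW90,OY01}. If $f$ and $g$ are independent two-sided standard Brownian motions with drifts $\mu<\mu'$, then $\tilde f$ and $\tilde g$ are independent standard Brownian motions with drifts $\mu'$ and $\mu$.
\item \emph{The joint law of the Busemann functions}~\cite{SS23}, see also~\cite{FS20}. Let $f_1,\dots,f_n$ be independent two-sided standard Brownian motions with drifts $0<\mu_1<\dots<\mu_n$, and let $\mathcal T_i$ be $\mathcal T$ acting on the entries $i$ and $i+1$. Then $(a_{\mu_j})_{j\le n}$ has the law of $(\eta_j)_{j\le n}$, where $\eta_j$ is the first entry of $\mathcal T_1\mathcal T_2\cdots\mathcal T_{j-1}(f_1,\dots,f_n)$.
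\end{itemize}

This description singles out the smallest drift. The next lemma allows any drift to play that role. It rests on the braid relations for Pitman transforms, due to Biane, Bougerol and O'Connell~\cite{BBO05}; two-sided versions appear in~\cite{DV24}. We include the proof.

\begin{lem}\label{lemRep}
For each $j$ there are processes $(g_i)_{i\ne j}$, jointly independent of $\eta_j$, such that, up to additive constants,
\begin{equation}\label{eqRep}
 \eta_i(x)=\eta_j(x)+
 \begin{cases}
 \sup_{y\le x}\big(g_i(y)-\eta_j(y)\big),&i>j,\\
 \sup_{y\ge x}\big(g_i(y)-\eta_j(y)\big),&i<j.
 \end{cases}
\end{equation}
\end{lem}

\begin{proof}
Write $\phi=g-f$. For $x\le y$,
\begin{equation}\label{eqIso}
 \max_{[x,y]}(\phi-2M)=\max_{[x,y]}\phi-M(x)-M(y).
\end{equation}
This is clear if $M(y)=M(x)$. Otherwise $\max_{[x,y]}\phi=M(y)$, and the left side equals $-M(x)$, attained at the first point where $\phi$ reaches $M(x)$.

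Identity \eqref{eqIso} says that $\max_{x\le z\le y}[g(z)-g(x)+f(y)-f(z)]$ is unchanged when $(f,g)$ is replaced by $(\tilde f,\tilde g)$. Letting $y\to\infty$ in it also gives the inversion formula
\begin{equation}\label{eqInv}
 f(x)=\tilde f(x)+\sup_{y\ge x}\big(\tilde g(y)-\tilde f(y)\big).
\end{equation}

Consider three functions $(f,g,h)$ with increasing slopes. The first entry of $\mathcal T_2\mathcal T_1\mathcal T_2(f,g,h)$ is
\[
 x\mapsto\sup_{y\le z\le x}\big[h(y)+g(z)-g(y)+f(x)-f(z)\big].
\]
The first entry of $\mathcal T_1\mathcal T_2\mathcal T_1(f,g,h)$ is the same expression with $(\tilde f,\tilde g)$ in place of $(f,g)$, so the two agree. The symmetry $(f,g,h)\mapsto(-h,-g,-f)$ exchanges $\mathcal T_1$ and $\mathcal T_2$, so the third entries agree as well. The sum of the entries is preserved. Hence $\mathcal T_1\mathcal T_2\mathcal T_1=\mathcal T_2\mathcal T_1\mathcal T_2$.

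For an ordering $\sigma$ of the drifts, let $f^\sigma$ be obtained from $(f_1,\dots,f_n)$ by applying the $\mathcal T_i$ along a reduced word for $\sigma$. Any two reduced words are connected by braid and commutation moves, so $f^\sigma$ is well defined. By Burke's theorem its entries are independent Brownian motions.

Two orderings that differ by a transposition of the positions $i$ and $i+1$ are related by $\mathcal T_i$ or its inverse. Therefore the first entry of $f^\sigma$ depends only on the first drift of $\sigma$. It equals $\eta_j$ if that drift is $\mu_j$.

Fix $\sigma$ starting with $\mu_j$. For $i\ne j$, bring $\mu_i$ to the second position by transpositions that leave the first position alone, and let $g_i$ be the resulting second entry. It is a function of the entries $2,\dots,n$ of $f^\sigma$, which are independent of $\eta_j$. Exchanging the first two positions produces $\eta_i$. This is done by $\mathcal T$ if $i>j$ and by \eqref{eqInv} if $i<j$, which gives \eqref{eqRep}.
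\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemND}]
Represent the family $a$ by \eqref{eqRep}, with $a_{\mu+\delta}$ as the reference process $\eta_j$. The reflection $x\mapsto-x$ reverses the order of the drifts and exchanges the two cases of \eqref{eqRep}. So the family $b$ has a representation of the same form, with $b_{\mu-\delta}$ as the reference.

Condition on all the auxiliary processes $g_i$ and on the increments of the two reference processes on $(-\infty,y]$. Their increments on $[y,\infty)$ remain independent Brownian motions with drift. The increments on $(-\infty,y]$ of the $S_{\delta'}$ with $\delta'\ge\delta$ are now fixed.

For a smaller drift and $x\le x'\le y$, write $\Phi=g_i-\eta_j$. Then \eqref{eqRep} gives
\[
 \eta_i(x')-\eta_i(x)=\eta_j(x')-\eta_j(x)-\Big(\max_{[x,x']}\Phi-\sup_{[x',\infty)}\Phi\Big)^+.
\]
This is decreasing in the increments of $\eta_j$ on $[y,\infty)$. Consequently $F$ is increasing in the increments of the two reference processes on $[y,\infty)$, and so is $G$.

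Increasing functionals of Brownian increments are positively correlated, by the Harris--FKG inequality~\cite{Barb05}. The conditional mean of $G$ is $\E G$. Averaging over the conditioning proves the claim.
\end{proof}

\section{Asymptotic analysis}\label{secAsy}

It remains to compare the profiles $Z_r^\pm$ with the stationary ones. This is done through the point where a long geodesic leaves the strip of height $r$. Fix an admissible pair $(K,r_0)$; constants may depend on it.

\begin{lem}\label{lemComp}
There is $C_1$ such that the following holds for large $r$, almost surely on $\bigcap_{r'\ge r}\G_{r'}$. Let $\theta\in[1/K,K]$, and let $\mu_-,\mu_+>0$ be deterministic with
\[
 \frac1{2K}\le\mu_+^{-2}\le\theta-C_1\rho_r,\qquad\theta+C_1\rho_r\le\mu_-^{-2}\le2K.
\]
Then, for $0\le x\le r^{2/3}$,
\[
 a_{\mu_-}(x)+b_{\mu_+}(x)\le Z_r^+(x;\theta),\qquad a_{\mu_+}(-x)+b_{\mu_-}(-x)\le Z_r^-(x;\theta).
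\]
\end{lem}

\begin{proof}
Let $\theta'\in[1/(2K),2K]$, $|x|\le r^{2/3}$ and $R>r$. Consider a geodesic from $(x,1)$ to $(\theta'R,R)$, and put $X_{r'}=s_{r'}-x$ for $r\le r'\le R$, with $s_R=\theta'R$. By downward induction from $R$, the ratio $X_{r'}/r'$ stays bounded above and below, Lemma~\ref{lemMid} applies, and \eqref{eqChain} holds at every scale. Hence $|s_r-\theta'r|\le Cr\rho_r$, uniformly in $R$. Take $C_1=C+K$.

Suppose $x\ge0$ and $\theta'=\mu_+^{-2}$. Then $s_r\le v:=\theta r-w_r$. A path from $(0,1)$ may join the geodesic at $(s_r,r)$. Together with \eqref{eqCross} this gives
\[
 V_R(x,\theta'R)-V_R(0,\theta'R)\le V_r(x,s_r)-V_r(0,s_r)\le V_r(x,v)-V_r(0,v).
\]
As $R\to\infty$, the left side tends to $b_{\mu_+}(x)$.

For $x\le0$ and $\theta'=\mu_-^{-2}$ we have $s_r\ge v:=\theta r+w_r$, and the same chain of inequalities bounds $b_{\mu_-}(x)$. The two bounds for $a$ follow by rotation. Adding them to those for $b$ gives the claim.
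\end{proof}

\begin{proof}[Proof of Proposition~\ref{propSmall}]
Let $\e$ be small and $H=\log(1/\e)$. Let $m=2^J$ be the largest power of two not exceeding $(\e^2H)^{-2}$. With $\delta_j$ as in \eqref{eqScales}, let $\ell_j$ be the smallest power of two with $\ell_j\ge H\delta_j^{-3}$. Since $m^{-1/2}\le\delta_j\le m^{-1/10}$, for small $\e$ we have
\begin{equation}\label{eqRange}
 r_0\le\e^{-1}\le\ell_j\le\e^{-7}\le R,\qquad\rho_{\ell_j}\le2\delta_j,\qquad\ell_j^{2/3}\ge\delta_j^{-2}\ge2^j.
\end{equation}
Moreover $\e\sqrt H\le m^{-1/4}$, so that
\begin{equation}\label{eqErr}
 \e\sqrt{\ell_j}\le2m^{-1/4}\delta_j^{-3/2}=2\cdot2^{j/2}\,2^{(j-J)/4}\kappa_j^{-3/2}=2\kappa_j2^{j/2}.
\end{equation}
By Lemma~\ref{lemGood}, the event $\G=\bigcap_{r\ge1/\e}\G_r$ fails with probability at most $C\e^2$.

Suppose that $\G$ occurs and that $d_R\le\e$, the minimum being attained at $\theta$. Choose $\mu\in m^{-1/2}\Z$ with $|\mu-\theta^{-1/2}|\le m^{-1/2}$. Recall that $m^{-1/2}\le\delta_j$ and $\rho_{\ell_j}\le2\delta_j$. Hence there is a constant $A$, depending only on $K$, such that for small $\e$ the numbers $\mu_\pm=\mu\pm A\delta_j$ satisfy the hypotheses of Lemma~\ref{lemComp} with $r=\ell_j$, for every $j$. That lemma, \eqref{eqRange} and \eqref{eqErr} give
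\[
 S_{\mp A\delta_j}(\pm x)\le Z_{\ell_j}^\pm(x;\theta)\le K+\e\sqrt{\ell_j}\le K+2\kappa_j2^{j/2}
\]
for $0\le j\le J$ and $0\le x\le2^j$. In other words, $\mathcal E^+\cap\mathcal E^-$ occurs for this $\mu$.

There are at most $C\sqrt m$ possible values of $\mu$. By Proposition~\ref{propPers},
\[
 \Pb(d_R\le\e)\le C\e^2+C\sqrt m\cdot\frac1m\le C\e^2\log(1/\e).\qedhere
\]
\end{proof}

\begin{rem}
The dynamics enters only through Proposition~\ref{propHit} and its symmetries. The logarithm in Proposition~\ref{propSmall} comes from the factor $(\log r)^{1/3}$ in the window $w_r$. Its power matters: with $(\log(1/\e))^{p}$ for some $p>1$, the final capacity argument would fail.
\end{rem}

\end{document}
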